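\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Capa}{\operatorname{Cap}}
\title{The polygonal isocapacitary inequality for convex plates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that, for every \(n\ge5\), the regular \(n\)-gon has strictly smaller electrostatic capacity than any other convex plate of the same area with at most \(n\) sides. For convex polygons this settles a problem of Pólya and Szegő, who treated triangles and quadrilaterals. The result holds for all Riesz capacities of exponent \(0<q<2\) and for right prisms of given height. We divide the whole plane into cells, rearrange a test function on each cell into a monotone function on a wedge, and pair it with a transplanted copy of the field of the regular polygon. It follows that the capacities of regular polygons of unit area form a decreasing convex sequence from the square onwards. We also obtain a sharp hexagonal bound for convex tilings.
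\end{abstract}
\maketitle

\section{Introduction}\label{sec:1}

A flat conducting plate of given area has the least electrostatic capacity when it is a disk. Pólya and Szegő showed by Steiner symmetrization that the equilateral triangle and the square play the same role among triangles and quadrilaterals. They obtained the analogous results for logarithmic capacity, torsional rigidity and principal frequency, and in 1951 they posed the problem of extending these theorems to polygons with more sides \cite[p.~158]{PS}.

For \(0<q<2\), the Riesz capacity of a polygon \(P\subset\R^2\) is
\[
 C_q(P)=\Bigl(\inf_\mu\iint\frac{d\mu(X)\,d\mu(X')}{|X-X'|^q}\Bigr)^{-1},
\]
where \(\mu\) ranges over the probability measures on \(\overline P\). Thus \(C_1(P)\) is the electrostatic capacity of \(P\) as a plate in \(\R^3\). The ratio \(F(P)=|P|^{-q/2}C_q(P)\) depends only on the shape of \(P\). We fix \(q\), write \(R_n\) for a regular \(n\)-gon, and set \(c_n=F(R_n)\).

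\begin{theorem}[Polygonal isocapacitary inequality]\label{th:main}
Let \(0<q<2\) and \(n\ge5\). There is a number \(d_n>0\) such that every convex polygon \(P\) with \(k\ge3\) sides satisfies
\begin{equation}\label{eq:main}
 F(P)\ge c_n+(n-k)d_n ,
\end{equation}
with equality only if \(P\) is similar to \(R_n\). In particular, the regular \(n\)-gon is the only minimizer of \(C_q\), up to congruence, among convex polygons of given area with at most \(n\) sides.
\end{theorem}

The minimality of \(R_3\) and \(R_4\) follows from Steiner symmetrization; see \cite{PS} for \(q=1\) and \cite{Be,MH} for symmetrization of Riesz capacities. The problem of Pólya and Szegő is therefore solved for convex plates with any number of sides. We do not treat nonconvex polygons, and Section~\ref{sec:7} describes the obstacle.

Solynin and Zalgaller proved the inequality for logarithmic capacity \cite{SZ}. The inequality for torsional rigidity is due to Bogosel, Bucur and Fragalà \cite{BBF2} and to Wang \cite{W}, and the one for the principal frequency to Wang \cite{W} and Li \cite{Li}. These results include nonconvex polygons. They concern problems posed in the plane, and conformal mapping is a main tool in \cite{SZ,W,Li}. The field of a plate is three-dimensional and extends over both sides of its edge. For this problem Laugesen proved that a rotationally symmetric conductor is minimal among its suitably normalized linear images \cite{La}. We know of no published proof that \(R_n\) is minimal among convex \(n\)-gons for any \(n\ge5\).

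We work in the half-space with coordinates \((X,z)=(x,y,z)\) and measure \(d\sigma=z^{q-1}\,dX\,dz\). Fix \(H\ge0\). Call a function \(u\colon\R^2\times[0,\infty)\to[0,1]\) \emph{admissible} for \(P\) if it is Lipschitz, has compact support and equals one on \(P\times[0,H]\). Put
\[
 \mathcal E(u;K)=\int_{K\times(0,\infty)}|\nabla u|^2\,d\sigma,\qquad
 \Capa(P)=\inf_{u\text{ admissible}}\mathcal E(u;\R^2).
\]
For \(H=0\), \(\Capa(P)\) equals \(C_q(P)\) times a positive constant depending only on \(q\). This is the dual definition of Riesz capacity \cite{Lk} combined with the extension of Caffarelli and Silvestre \cite{CS}. For \(q=1\) it is the Dirichlet principle.

For \(0<\alpha<\pi/2\), let \(W_\alpha=\{0<y<x\tan\alpha\}\). Let \(S_\alpha\) be the intersection of \(\overline W_\alpha\) with the closed unit disk, and let \(h_\alpha(\xi)=\max_{s\in S_\alpha}\xi\cdot s\). For \(A>0\), let \(T\) be the right triangle of area \(A\) cut from \(W_\alpha\) by a line \(x=\mathrm{const}\). We denote by \(\mathcal M(\alpha,A)\) the class of Lipschitz functions \(v\) on \(W_\alpha\times[0,\infty)\) that have bounded support, are nonincreasing in \(x\) and in \(y\), and equal one on \(T\times[0,H]\). For such functions put
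\[
 \mathcal E_\alpha(v)=\int_{W_\alpha\times(0,\infty)}\bigl(h_\alpha(-\nabla_Xv)^2+v_z^2\bigr)\,d\sigma .
\]
A \emph{half-cell} of angle \(\alpha\) is a pair \((K,D)\) of nonempty open planar sets such that \(D\) is bounded and, in suitable Cartesian coordinates,
\begin{equation}\label{eq:half}
 K+\overline W_\alpha\subset K,\qquad D=K\cap\{x<c+c'y\}\quad\text{for some }c\in\R,\ c'\ge0 .
\end{equation}

There are three steps in the proof. Lemma~\ref{th:partition} divides the plane into at most \(2k\) half-cells, each containing a part of \(P\) whose area is proportional to its angle. Proposition~\ref{th:rearr} replaces a test function on a half-cell by a member of \(\mathcal M(\alpha,|D|)\) with no more energy. Proposition~\ref{th:support} bounds this energy below by an affine function of the angle, and the bound is exact for the regular polygon.

This division of the argument is that of \cite{BBF2,W,Li}. The weighted cells were introduced in \cite{BBF1}, following the triangle covers of \cite{SZ}. Our second and third steps use different methods. The rearrangement acts in the same way at every height \(z\), which is why it controls the vertical derivative. It also produces monotone functions. This allows us to discard a component of the transplanted field that would be too large on wide wedges.

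\subsection{Proof of the main theorem}

\noindent\textit{Proof of Theorem~\ref{th:main}.}\enspace Scale so that \(R_n\) has inradius one and \(|P|=|R_n|\). Put
\[
 \beta=\pi/n,\qquad A_0=|R_n|/(2n),\qquad E_0=\Capa(R_n)/(2n).
\]
Lemma~\ref{th:partition} provides \(N\le2k\) half-cells \((K_i,D_i)\) with disjoint \(K_i\) and \(D_i\subset P\). Write their angles as \(\kappa_i\beta\). Then \(|D_i|=\kappa_iA_0\) and \(\sum_i\kappa_i=2n\). If \(u\) is admissible for \(P\), Propositions~\ref{th:rearr} and~\ref{th:support} give
\[
 \mathcal E(u;K_i)\ge\kappa_iE_0+(\kappa_i-1)\Gamma+\delta(\kappa_i-1)^2,
\]
where \(\Gamma,\delta>0\) depend only on \(n,q,H\). Sum over \(i\) and take the infimum over \(u\). We obtain
\begin{equation}\label{eq:sum}
 \Capa(P)\ge\Capa(R_n)+2(n-k)\Gamma+(2k-N)\Gamma+\delta\sum_i(\kappa_i-1)^2 .
\end{equation}
For \(H=0\) this implies \eqref{eq:main}, with \(d_n\) a positive multiple of \(\Gamma\).

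\emph{Equality.} If the last two terms of \eqref{eq:sum} vanish, then \(N=2k\) and every \(\kappa_i\) equals one. Hence \(k=n\) and all the angles equal \(\pi/k\). The last assertion of Lemma~\ref{th:partition} shows that \(P\) is regular.\qed

\section{Rearrangement on a half-cell}\label{sec:2}

\begin{proposition}[Comparison with a right triangle]\label{th:rearr}
Let \((K,D)\) be a half-cell of angle \(\alpha\). Let \(u\colon\R^2\times[0,\infty)\to[0,1]\) be Lipschitz, with compact support, and equal to one on \(D\times[0,H]\). Then some \(v\in\mathcal M(\alpha,|D|)\) satisfies \(\mathcal E_\alpha(v)\le\mathcal E(u;K)\).
\end{proposition}

In this section \(t=\tan\alpha\), \(W=W_\alpha\) and \(S=S_\alpha\). We sort the sections of a set parallel to the \(x\)-axis by length, attach them to the oblique side of \(W\), and level their free ends wherever these increase with \(y\). The first operation is a compression of the kind used in \cite{BL}, and the second is a form of isotonic regression \cite{BBBB}.

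\subsection{Rearrangement of sets}

For a bounded open set \(E\), let \(L_E(y)\) be the length of \(\{x:(x,y)\in E\}\). Let \(\lambda_E\) be the right-continuous nonincreasing rearrangement of \(L_E\) on \([0,\infty)\), and let \(w_E=|\{L_E>0\}|\). For \(x\ge0\) put
\[
 \Psi_{E,x}(y)=\int_0^y\bigl[\lambda_E(s)-(x-s/t)_+\bigr]\,ds .
\]
Let \(M_E(x)\) be the maximum of this function on \([0,w_E]\), and let \(b_E(x)\) be the largest point of that interval where it is attained. Define
\[
 E^*=\{(x,y)\in W:y<b_E(x)\}.
\]

\begin{lemma}[Properties of the rearrangement]\label{th:sets}
Let \(E\) and \(E'\) be bounded open sets.
\begin{enumerate}
\item The function \(b_E\) is nonincreasing, and \(E\subset E'\) implies \(E^*\subset E'^*\).
\item The set \(E^*\) is bounded, and \(|E^*\cap\{x>x_0\}|=M_E(x_0)\). In particular \(|E^*|=|E|\).
\item If \(E+\varepsilon S\subset E'\), then \(E^*+\varepsilon S\subset E'^*\).
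\end{enumerate}
\end{lemma}

\noindent\textit{Proof.}\enspace If \(E\subset E'\) and \(x'\le x\), then \(\Psi_{E',x'}-\Psi_{E,x}\) is nondecreasing. Hence the maximum of \(\Psi_{E',x'}\) on \([0,b_E(x)]\) is attained at the right endpoint, and \(b_{E'}(x')\ge b_E(x)\). This proves (1).

The function \(M_E\) is Lipschitz and \(M_E(0)=|E|\). Both \(M_E(x)\) and \(b_E(x)\) vanish for \(x>\lambda_E(0)+w_E/t\). Since \(\partial_x\Psi_{E,x}(y)=-\min(y,tx)\), we have \(M_E'(x)=-\min(b_E(x),tx)\) almost everywhere. The last minimum is the length of the section of \(E^*\) at \(x\), which gives (2).

For (3), take \((\xi,\eta)\in\varepsilon S\) and \(0\le\eta'\le\eta\). At every ordinate in \([0,\eta']\), the section of \(\varepsilon S\) is an interval of length at least \(\xi-\eta'/t\). The Brunn--Minkowski inequality on the line therefore gives
\[
 \{L_{E'}>a+\xi-\eta'/t\}\supset\{L_E>a\}+[0,\eta']\qquad(a\ge0).
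\]
Applying it once more to the sum on the right, we find
\begin{equation}\label{eq:BM1}
 \lambda_{E'}(y+\eta')\ge\lambda_E(y)+\xi-\eta'/t\qquad(0\le y<w_E).
\end{equation}

Now let \((x,y)\in E^*\) and \(b=b_E(x)>0\). By \eqref{eq:BM1}, \(w_{E'}\ge b+\eta\). Taking \(\eta'=0\) shows that \(\Psi_{E',x+\xi}-\Psi_{E,x}\) is nondecreasing on \([0,b]\). Since \(b\) is a maximum point, \(\lambda_E(b-)\ge(x-b/t)_+\). For \(b<s<b+\eta\), \eqref{eq:BM1} then gives
\[
 \lambda_{E'}(s)\ge(x-b/t)_++\xi-(s-b)/t\ge(x+\xi-s/t)_+ .
\]
So the maximum of \(\Psi_{E',x+\xi}\) on \([0,b+\eta]\) is attained at \(b+\eta\). Thus \(b_{E'}(x+\xi)\ge b+\eta>y+\eta\), and \((x+\xi,y+\eta)\in E'^*\).\qed

\begin{lemma}[The image of the plate]\label{th:plate}
Let \((K,D)\) be a half-cell of angle \(\alpha\), and define \(h>0\) by \(|D|=th^2/2\). Then \(D^*=W\cap\{x<h\}\) up to a null set.
\end{lemma}

\noindent\textit{Proof.}\enspace For \(s\ge0\) let \(D_s=K\cap\{x<c-s+c'y\}\). The nonempty sections of \(K\) parallel to the \(x\)-axis are half-lines, so \(|D_s|=\int(L_D-s)_+\,dy\). Because \(c'\ge0\), \eqref{eq:half} gives
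\[
 D_s+(\overline W\cap\{x\le s\})\subset D .
\]
The planar Brunn--Minkowski inequality yields \(|D_s|\le t(h-s)_+^2/2\). For \(0\le y\le th\), take \(s=h-y/t\). Then
\[
 \int_0^y\lambda_D\le sy+|D_s|\le hy-\frac{y^2}{2t},
\]
which says that \(\Psi_{D,h}(y)\le0\). For \(y>th\) the same conclusion follows from \(\int\lambda_D=|D|\). Hence \(M_D(h)=0\), and Lemma~\ref{th:sets}(2) completes the proof.\qed

\subsection{Rearrangement of functions}

We derive the energy inequality from Lemma~\ref{th:sets}(3), as is done for smoothing rearrangements in \cite{BS,BGGK}.

\smallskip
\noindent\textit{Proof of Proposition~\ref{th:rearr}.}\enspace For a nonnegative, compactly supported Lipschitz function \(f\) on \(\R^2\), and for \(X\in W\), put
\[
 f^*(X)=\sup\{\ell>0:X\in(K\cap\{f>\ell\})^*\},
\]
with \(\sup\emptyset=0\). By Lemma~\ref{th:sets}, \(f^*\) has bounded support and is nonincreasing in \(x\) and \(y\). The rearrangement of sets preserves inclusion and area. The layer-cake formula therefore gives
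\begin{equation}\label{eq:contr}
 \|f^*-g^*\|_{L^2(W)}\le\|f-g\|_{L^2(K)},\qquad \sup|f^*-g^*|\le\sup|f-g| .
\end{equation}

Let \(f_\varepsilon(X)\) be the maximum of \(f\) on the closed disk of radius \(\varepsilon\) about \(X\). Since \(K+\varepsilon S\subset K\), Lemma~\ref{th:sets}(3) gives
\begin{equation}\label{eq:smooth}
 f^*(X)\le(f_\varepsilon)^*(X+s)\qquad(X\in W,\ s\in\varepsilon S).
\end{equation}
With \eqref{eq:contr}, this shows that \(0\le f^*(X)-f^*(X+s)\le\operatorname{Lip}(f)|s|\) for \(s\in\overline W\). Every vector is the difference of two vectors in \(\overline W\) whose lengths are at most a fixed multiple of its own. Hence \(f^*\) is Lipschitz.

At a point where \(f^*\) is differentiable, \eqref{eq:smooth} implies
\[
 \liminf_{\varepsilon\downarrow0}\varepsilon^{-1}\bigl((f_\varepsilon)^*-f^*\bigr)\ge h_\alpha(-\nabla f^*)\ge0 .
\]
Also \((f_\varepsilon-f)/\varepsilon\to|\nabla f|\) boundedly and almost everywhere. Fatou's lemma and \eqref{eq:contr} give
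\[
 \int_Wh_\alpha(-\nabla f^*)^2\le\int_K|\nabla f|^2 .
\]

Set \(v(\cdot,z)=u(\cdot,z)^*\). Applying \eqref{eq:contr} to two values of \(z\) shows that \(v\) is Lipschitz and that \(\int_Wv_z^2\le\int_Ku_z^2\) for almost every \(z\). Integration against \(z^{q-1}\,dz\) proves the energy inequality. By Lemma~\ref{th:plate} and continuity, \(v\in\mathcal M(\alpha,|D|)\).\qed

\section{The field of the regular polygon}\label{sec:3}

From now on \(n\ge5\) and \(\beta=\pi/n\). Center \(R_n\) at the origin with one side on the line \(x=1\). Then \(R_n\cap W_\beta=W_\beta\cap\{x<1\}\). By the parallelogram law, all minimizing sequences for \(\Capa(R_n)\) converge in energy to the same function \(U\). It has the symmetries of \(R_n\), and
\begin{equation}\label{eq:EL}
 \int_{W_\beta\times(0,\infty)}\nabla U\cdot\nabla\varphi\,d\sigma=E_0
\end{equation}
for each Lipschitz \(\varphi\) of bounded support that equals one on \((R_n\cap W_\beta)\times[0,H]\). To see this, extend \(\varphi\) by reflection and use the Euler equation.

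Let \((r,\theta)\) be polar coordinates in the plane, and let \(j_r,j_\theta\) be the polar components of the horizontal field \(j=-\nabla_XU\). In this section and the next, integrals against \(d\sigma\) are taken over \(W_\beta\times(0,\infty)\). Put \(\zeta=(1-1/x)_+\) and \(m=3n/2+2\ge19/2\).

\begin{proposition}[Direction and decay of the field]\label{th:field}
Almost everywhere in \(W_\beta\times(0,\infty)\),
\begin{equation}\label{eq:direction}
 0\le-j_\theta\le j_r\tan\theta .
\end{equation}
Define a measure \(\mu\) on \((0,\infty)\) by \(\int g\,d\mu=\int g(x)j_\theta^2\sec^2\theta\,d\sigma\). Its total mass \(\Theta\) is finite and positive. If \(g\) is nondecreasing on \([1,\infty)\), then
\begin{equation}\label{eq:inner}
 \int_0^1g(1/x)\,d\mu\le\mu((0,1))\cdot\frac{17}2\int_0^1g(1/x)\,x^{15/2}\,dx .
\end{equation}
Moreover,
\begin{equation}\label{eq:outer}
 \int_1^\infty\zeta\,d\mu\le\frac{\mu((1,\infty))}{m},\qquad
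 \int_1^\infty\zeta^2\,d\mu\le\frac{2\mu((1,\infty))}{m(m+1)} .
\end{equation}
\end{proposition}

Under the probability density \(\frac{17}2x^{15/2}\) on \((0,1)\), the means of \(1/x\) and \(1/x^2\) are \(17/15\) and \(17/13\).

\smallskip
\noindent\textit{Proof.}\enspace Take a minimizing sequence with the symmetries of \(R_n\). We may apply to it either Steiner symmetrization in \(y\), or the nondecreasing rearrangement in \(\theta\) on \((0,\beta)\) followed by reflection. Both operations preserve admissibility. Neither increases the energy \cite{Ka,BS}, since the weight is constant along the lines and arcs involved. The limit is still \(U\), so \(U_y\le0\) and \(U_\theta\ge0\) in the wedge. This is \eqref{eq:direction}.

Put \(\psi=U_\theta=-rj_\theta\) and
\[
 V(x)^2=\int_0^\infty\!\!\int_0^{x\tan\beta}\psi^2z^{q-1}\,dy\,dz .
\]
Then \(d\mu=V^2x^{-2}\,dx\), and \(\Theta\le E_0\sec^2\beta\). If \(\Theta=0\), then \(U\) is rotationally invariant and attains its maximum at points of \(\{z=0\}\) outside \(\overline R_n\). After even reflection in \(z\), this contradicts the strong maximum principle \cite{FKS}.

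We use Carleman's method of differential inequalities \cite{Ca}. Let \(\chi(X)\) be a cutoff with compact support in \(\R^2\setminus\partial R_n\). A difference quotient of \(U\) under a small rotation, multiplied by \(\chi^2\), is an allowed variation for \(U\) and for its rotated copy. The Caccioppoli inequality then shows that \(\chi\psi\) has finite energy and that the equation for \(\psi\) can be tested with \(\chi^2\psi\). By symmetry, \(\psi\) vanishes on both sides of the wedge. For each nonnegative Lipschitz \(\varphi(x)\) with compact support in \((0,1)\cup(1,\infty)\), we get
\[
 \int\bigl(\varphi|\nabla\psi|^2+\varphi'\psi\psi_x\bigr)\,d\sigma=0 .
\]

Put \(p=3n/4\). Since \(n\ge5\),
\[
 \pi^2\cot^2\beta\ge n^2-2\pi^2/3\ge p(p+1).
\]
The Cauchy--Schwarz inequality for \(\psi_x\) and the Poincaré inequality in \(y\) give
\[
 \int\bigl(\varphi V'^2+\varphi'VV'+p(p+1)\varphi V^2x^{-2}\bigr)\,dx\le0 .
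\]
Replace \(\varphi\) by \(\varphi/(V+\varepsilon)\) and let \(\varepsilon\downarrow0\). It follows that \(V''\ge p(p+1)V/x^2\) in the sense of distributions on \((0,1)\) and on \((1,\infty)\). On each of these intervals, the functions
\[
 x^{2p+2}(x^{-p-1}V)'\qquad\text{and}\qquad x^{-2p}(x^pV)'
\]
are therefore nondecreasing.

If the first were negative at a point of \((0,1)\), then \(V\) would exceed a positive multiple of \(x^{-p}\) near zero. If the second were positive at a point of \((1,\infty)\), then \(V\) would exceed a positive multiple of \(x^{p+1}\) near infinity. Both are impossible because \(\Theta<\infty\). Thus the density of \(\mu\) is a nondecreasing multiple of \(x^{2p}\) on \((0,1)\), and a nonincreasing multiple of \(x^{-2p-2}\) on \((1,\infty)\). Chebyshev's integral inequality gives \eqref{eq:inner}, since \(2p\ge15/2\). It also gives \eqref{eq:outer}, since \(x^{-2p-2}\,dx\) corresponds to \((1-\zeta)^{m-2}\,d\zeta\).\qed

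\section{A supporting line for the energy on a wedge}\label{sec:4}

\begin{proposition}[Affine lower bound]\label{th:support}
There are \(\Gamma,\delta>0\), depending only on \(n,q,H\), such that
\[
 \mathcal E_{\kappa\beta}(v)\ge\kappa E_0+(\kappa-1)\Gamma+\delta(\kappa-1)^2
\]
whenever \(0<\kappa<n/2\) and \(v\in\mathcal M(\kappa\beta,\kappa A_0)\).
\end{proposition}

The proof is a transplantation in the sense of Pólya and Schiffer \cite{PSch}. We use a map that has constant Jacobian and sends rays to half-lines. For \(0<\theta<\beta\) write
\begin{gather*}
 t=\tan\theta,\quad \tilde t=\tan\kappa\theta,\quad f=\sec\theta,\quad \nu=2\theta/\sin2\theta,\quad \rho=1-1/\kappa,\\
 w=\kappa\tilde t-t,\qquad w_1=t+\theta f^2=t(1+\nu),\qquad \Delta=w-\rho w_1 .
\end{gather*}
The constants in the proposition will be
\[
 \Gamma=2\int\Bigl(\frac{w_1}{x}\,j_r|j_\theta|-j_\theta^2\Bigr)\,d\sigma,\qquad \delta=\frac{\Theta}{10n}.
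\]
The integral converges by \eqref{eq:inner} and the Cauchy--Schwarz inequality.

We record some elementary bounds. Convexity of the tangent gives
\begin{equation}\label{eq:tan}
 \tilde t\ge t\bigl(1+(\kappa-1)\nu\bigr),\qquad
 \kappa\Delta\ge(\kappa-1)^2t\bigl(1+(\kappa+1)\nu\bigr).
\end{equation}
For \(0<\theta\le\pi/5\),
\begin{equation}\label{eq:num}
 \begin{gathered}
 w_1<1.7,\qquad (w_1\cos\theta)^2<1.87,\qquad 0.86<\nu\cos^2\theta\le1,\\
 (4\nu-1)\cos^2\theta>2.8,\qquad 0\le\nu-1\le0.81\,(2\theta/\pi).
 \end{gathered}
\end{equation}
Indeed, \(\nu\cos^2\theta=\theta\cot\theta\), the first four expressions are monotone, and \(\nu\) is convex. So it is enough to check the endpoints. Finally,
\begin{equation}\label{eq:cot}
 0\le k_1\cot k_1\phi-k_2\cot k_2\phi\le\tfrac\pi2(k_2-k_1)\qquad(0<k_1<k_2,\ \ 0<k_2\phi\le\tfrac\pi2),
\end{equation}
because \((u-\sin u\cos u)/\sin^2u\) increases from \(0\) to \(\pi/2\) on \((0,\pi/2]\).

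\subsection{A map between wedges}

Translate the target wedge \(W_{\kappa\beta}\) so that the side of its triangle opposite the apex lies on \(x=0\). The apex is then at \((-(\kappa\tan\beta/\tan\kappa\beta)^{1/2},0)\). Let \(e=(\cos\kappa\theta,\sin\kappa\theta)\) and \(e^\perp=(-\sin\kappa\theta,\cos\kappa\theta)\). Consider the line of direction \(e\) that divides the target triangle in the same ratio as the ray of angle \(\theta\) divides \(R_n\cap W_\beta\). Let \((0,Y(\theta))\) be the point where it crosses \(x=0\), and let \(fe^{-\omega(\theta)}\) be the length of its chord in the triangle. Explicitly, for \(\kappa\le1\),
\[
 Y=(\kappa t\tilde t)^{1/2},\qquad e^{2\omega}=\frac{\sin2\kappa\theta}{\kappa\sin2\theta}.
\]
For \(\kappa>1\),
\begin{gather*}
 Y=(\kappa\tan\beta\tan\kappa\beta)^{1/2}-\bigl(\kappa(\tan\beta-t)(\tan\kappa\beta-\tilde t)\bigr)^{1/2},\\
 e^{2\omega}=\frac{\cos\beta\,\cos\kappa\theta\,\sin\kappa(\beta-\theta)}{\kappa\cos\kappa\beta\,\cos\theta\,\sin(\beta-\theta)}
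 =\frac{\int_\theta^\beta(\cos\kappa\theta/\cos\kappa\phi)^2\,d\phi}{\int_\theta^\beta(\cos\theta/\cos\phi)^2\,d\phi}.
\end{gather*}
In both cases \(Y\) and \(\omega\) are smooth on \([0,\beta]\), and \(\omega\ge0\). Put \(c=\cosh\omega\) and \(s=\sinh\omega\). Differentiation gives
\begin{equation}\label{eq:Y}
 Y'\cos\kappa\theta=\kappa fc .
\end{equation}

Recall that \(x=r/f\), and define
\[
 \Phi(r,\theta)=(0,Y)+f(Q-c)\,e,\qquad Q=(x^2+s^2)^{1/2}.
\]
We have \(\Phi_r=(x/Q)e\), and \(\Phi_\theta\cdot e^\perp=\kappa fQ\) by \eqref{eq:Y}. Hence \(\Phi\) has Jacobian \(\kappa\) with respect to area.

The image of the ray of angle \(\theta\) is the half-line of direction \(e\) issuing from the inner end \((0,Y)-fe^{-\omega}e\) of the chord. The velocity of this point has component \(\kappa fs\ge0\) along \(e^\perp\). As \(\theta\) increases, the point therefore moves towards the apex along the lower side if \(\kappa<1\), and away from the apex along the upper side if \(\kappa>1\). Since the slopes increase, the half-lines are disjoint. Thus \(\Phi\) maps \(W_\beta\) injectively into the target wedge, and it maps \(R_n\cap W_\beta\) into the target triangle. For \(\kappa=1\) it is a translation.

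\subsection{The transplanted field}

For planar vectors, write \(J\preceq G\) if both Cartesian components of \(G-J\) are nonnegative.

\begin{lemma}[A majorant for the transplanted field]\label{th:major}
There is a field \(G\) on \(W_\beta\times(0,\infty)\), with values in \(\overline W_{\kappa\beta}\), such that \(D\Phi\,j\preceq G\) and
\begin{equation}\label{eq:major}
 \kappa\int\bigl(|j|^2-|G|^2\bigr)\,d\sigma\ge(\kappa-1)\Gamma+\delta(\kappa-1)^2 .
\end{equation}
\end{lemma}

\noindent\textit{Proof.}\enspace For \(\kappa=1\) take \(G=j\), and set \(G=0\) wherever \(j=0\). At the other points we may normalize \(j_r=1\) and \(j_\theta=-\tau\), where \(0\le\tau\le t\) by \eqref{eq:direction}. Differentiating \((fQ)^2-(fc)^2=r^2-f^2\) along \(j\), we find that the derivative of \(f(Q-c)\) along \(j\) is
\[
 B_0=\frac xQ+\frac\tau x\Bigl(tc-\frac{ts^2}{Q}+\frac{s\omega'(Q-c)}{Q}\Bigr).
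\]
The vector \(\tilde te+e^\perp\) is a positive multiple of \((0,1)\). By \eqref{eq:Y},
\[
 D\Phi\,j=\Bigl(B_0-\frac\tau x\kappa\tilde tc\Bigr)e-\frac{\kappa\tau Q}{x}\,e^\perp .
\]
Add \(\kappa\tau(Q/x-1)(\tilde te+e^\perp)\) and use \(s^2/Q\ge Q-x\). Define \(\gamma\in[0,\pi/2)\) and \(g\in(0,1]\) by
\[
 \cos\gamma=x/Q,\qquad \sin\gamma=s/Q,\qquad g=(1+x)/(Q+c),
\]
so that \(Q-c=g(x-1)\). We obtain \(D\Phi\,j\preceq B_1e-\kappa\tau e^\perp\), where
\begin{equation}\label{eq:B1}
 B_1=\cos\gamma-\frac{w\tau}{x}+\tau\Bigl(\frac1x-1\Bigr)\bigl[w(1-g)-g\omega'\sin\gamma\bigr].
\end{equation}

Suppose that \(D\Phi\,j\preceq Be-\kappa_1\tau e^\perp\) with \(\kappa_1\ge0\). Replace \(B\) by \(B_+\). If the second Cartesian component of the resulting vector is negative, replace it by zero. This gives a vector \(G\in\overline W_{\kappa\beta}\) with \(D\Phi\,j\preceq G\) and \(|G|^2\le B_+^2+\kappa_1^2\tau^2\). We shall choose \(B\) and \(\kappa_1\) so that
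\begin{equation}\label{eq:point}
 |G|^2\le1+\tau^2-2\rho\Bigl(\frac{w_1\tau}{x}-\tau^2\Bigr)+Z\tau^2
\end{equation}
for an explicit function \(Z(x,\theta)\). Since \(\kappa\rho=\kappa-1\), inequality \eqref{eq:major} will follow from
\begin{equation}\label{eq:goal}
 \kappa\int Zj_\theta^2\,d\sigma\le-\delta(\kappa-1)^2 .
\end{equation}
To prove \eqref{eq:goal} we bound \(Z\cos^2\theta\) by a function of \(x\) and integrate against \(\mu\).

\subsection{Wider wedges}

Let \(\kappa>1\), so that \(0<\rho<1\) and \(w\ge\rho w_1\). Here
\[
 2\omega'=-w+\cot(\beta-\theta)-\kappa\cot\kappa(\beta-\theta),
\]
and \eqref{eq:cot} gives \(-w/2\le\omega'\le\pi\rho\kappa/4\). Set
\[
 a=\rho w_1(1/x-1)\quad(x<1),\qquad a=\pi\rho\kappa\zeta/4\quad(x>1).
\]

For \(x>1\), the last term in \eqref{eq:B1} is at most \(a\tau\sin\gamma\). For \(x<1\), we have \(Q\ge xc\) and hence \(g\ge\cos\gamma\). The bracket in \eqref{eq:B1} is then at most
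\[
 w\bigl(1-\cos\gamma\,(1-\tfrac12\sin\gamma)\bigr)\le w\sin\gamma,
\]
because \((1+u)(1-u/2)^2\ge1-u\) on \([0,1]\). Thus, for \(x<1\),
\[
 B_1\le\cos\gamma-w\tau-w\tau(1/x-1)(1-\sin\gamma),
\]
and we may replace \(w\) by \(\rho w_1\) in the last term. In both regions it follows that
\[
 B_1\le B-\Delta(1-\zeta)\tau,\qquad B=(1+a^2\tau^2)^{1/2}-\rho w_1\tau/x .
\]
Now add the vector \(\Delta(1-\zeta)\tau(e+e^\perp/\tilde t)\), which is a nonnegative multiple of \((0,1)\). We get \(D\Phi\,j\preceq Be-\kappa_1\tau e^\perp\) with
\[
 \kappa_1=b+(\kappa-b)\zeta>0,\qquad b=(t+\rho w_1)/\tilde t .
\]
Therefore \eqref{eq:point} holds with
\[
 Z=\kappa_1^2+\rho^2w_1^2/x^2+a^2-1-2\rho .
\]

Put \(\eta=\nu/(1-\rho+\rho\nu)\). Then \(1\le\eta\le\nu\) and \(\rho\eta\le1\). By \eqref{eq:tan}, \(b\le\bar b:=1+\rho-2\rho^2\eta\). Direct calculation gives
\[
 \kappa-\bar b=\rho^2(\kappa+2\eta),\qquad
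 1+2\rho-\bar b^2=\rho^2\bigl[4\eta\bigl(1+\rho(1-\rho\eta)\bigr)-1\bigr].
\]
Since \(\kappa\theta<\pi/2\), \eqref{eq:num} gives \(\nu-1\le0.81(1-\rho)\). Hence
\[
 (\nu-1)\bigl(1+\rho(\nu-1)\bigr)\le0.81\,(1+0.81/4)(1-\rho)<1-\rho .
\]
This is equivalent to \(1-\rho\eta>\nu-1\), and so \(\eta(1+\rho(1-\rho\eta))\ge\nu\). By \eqref{eq:num},
\begin{equation}\label{eq:b}
 (1+2\rho-\bar b^2)\cos^2\theta\ge2.8\rho^2 .
\end{equation}

For \(x<1\) we now have
\[
 \rho^{-2}Z\cos^2\theta\le-2.8+1.87\bigl(x^{-2}+(x^{-1}-1)^2\bigr).
\]
By \eqref{eq:inner}, the \(\mu\)-mean of the right side over \((0,1)\) is at most
\[
 -2.8+1.87\Bigl(\frac{34}{13}-\frac{34}{15}+1\Bigr)<-0.27 .
\]

For \(x>1\) we use \(\kappa_1\le\bar b+\rho^2(\kappa+2\eta)\zeta\). Since \(\bar b\le(1-\rho)(1+2\rho)\) and \(\eta\cos^2\theta\le1\),
\[
 \bar b(\kappa+2\eta)\cos^2\theta\le(1+2\rho)(3-2\rho)\le4,\qquad \rho(\kappa+2\eta)\le\kappa+1 .
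\]
Together with \eqref{eq:b} and \(1/x=1-\zeta\), these bounds give
\[
 \rho^{-2}Z\cos^2\theta\le-0.93+4.26\zeta+\bigl(1.87+(\kappa+1)^2+0.62\kappa^2\bigr)\zeta^2 .
\]
We have \(\kappa<(m-2)/3\) and \(m\ge19/2\). The coefficient of \(\zeta^2\) is therefore at most
\[
 (0.02+0.125+0.07)\,m(m+1).
\]
By \eqref{eq:outer}, the \(\mu\)-mean of the right side over \((1,\infty)\) is at most \(-0.93+0.45+0.43=-0.05\). Thus the left side of \eqref{eq:goal} is at most \(-0.05(\kappa-1)^2\Theta/\kappa\). This proves \eqref{eq:goal}, since \(\kappa<n/2\).

\subsection{Narrower wedges}

Let \(\kappa<1\). Then \(w\le0\), and \eqref{eq:tan} gives \(|w|\le(1-\kappa)w_1\). Also \(|w|\le t<1\). We have \(e^{2\omega}\le\nu<1.33\), so \(s<0.15\). By \eqref{eq:cot},
\[
 0\le\omega'=\kappa\cot2\kappa\theta-\cot2\theta\le\tfrac\pi2(1-\kappa).
\]

For \(x<1\), the last term in \eqref{eq:B1} is nonpositive. For \(x>1\), we have \(Q-x\le c-1\le s^2/2\), and hence \(1-g\le s\sin\gamma\). The last term is then at most \(a\tau\sin\gamma\) with \(a=2(1-\kappa)\zeta\), because \(1.7\cdot0.15+\pi/2<2\). In both regions we may take
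\[
 B=(1+a^2\tau^2)^{1/2}-w\tau/x,\qquad \kappa_1=\kappa .
\]
Where \(a\ne0\) we have \(|w|\tau/x\le1\). Consequently
\[
 |G|^2\le1-2w\tau/x+(\kappa^2+w^2/x^2+2a^2)\tau^2 .
\]
Write \(w=\rho w_1+\Delta\) in the linear term, and use \(\Delta\ge0\) and \(\tau\ge\tau^2/t\). This gives \eqref{eq:point} with
\[
 Z=\kappa^2-1-2\rho+\frac{w^2}{x^2}+2a^2-\frac{2\Delta}{xt}.
\]

Since \(\kappa(\kappa^2-1-2\rho)=(\kappa-1)^2(\kappa+2)\), \eqref{eq:tan} and \eqref{eq:num} yield
\[
 \frac{\kappa Z\cos^2\theta}{(\kappa-1)^2}\le\kappa+2\zeta-\frac{1.72(1+\kappa)}{x}+\frac{1.87\kappa}{x^2}+8\kappa\zeta^2 .
\]
The right side is affine in \(\kappa\), so we need only bound its means for \(\kappa=0\) and \(\kappa=1\).

On \((0,1)\), it is at most \(-1.72\) for \(\kappa=0\). For \(\kappa=1\) it equals \(1-3.44/x+1.87/x^2\), which increases with \(1/x\). By \eqref{eq:inner}, its \(\mu\)-mean is less than \(-0.45\).

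On \((1,\infty)\), the two expressions are \(-1.72+3.72\zeta\) and \(-0.57+1.7\zeta+9.87\zeta^2\). By \eqref{eq:outer}, both \(\mu\)-means are less than \(-0.19\). This proves \eqref{eq:goal} and completes the proof of Lemma~\ref{th:major}.\qed

\subsection{Pairing with a monotone function}

\noindent\textit{Proof of Proposition~\ref{th:support}.}\enspace The left side of \eqref{eq:major} is at most \(\kappa E_0\). Letting \(\kappa\downarrow0\) gives \(\Gamma\ge\delta>0\).

Let \(v\in\mathcal M(\kappa\beta,\kappa A_0)\), translated with the target wedge, and put \(\tilde v(X,z)=v(\Phi(X),z)\). This function is bounded and has bounded support. It equals one on \((R_n\cap W_\beta)\times[0,H]\), and it is Lipschitz outside any neighborhood of \(r=0\). The vector \(\xi=-(\nabla_Xv)\circ\Phi\) has nonnegative components. Lemma~\ref{th:major} therefore gives
\[
 \nabla_XU\cdot\nabla_X\tilde v=(D\Phi\,j)\cdot\xi\le G\cdot\xi\le|G|\,h_{\kappa\beta}(\xi),
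\]
and so
\begin{equation}\label{eq:pair}
 2\nabla U\cdot\nabla\tilde v\le|G|^2+U_z^2+h_{\kappa\beta}(\xi)^2+\tilde v_z^2 .
\end{equation}

Let \(\chi(r)\) increase linearly from zero at \(r=\varepsilon\) to one at \(r=2\varepsilon\), and be constant elsewhere. Fix an admissible \(u_0\) for \(R_n\), and apply \eqref{eq:EL} to \(\chi\tilde v+(1-\chi)u_0\). The gradient of this function differs from \(\chi\nabla\tilde v\) by a field that is bounded in \(L^2(d\sigma)\) and supported in \(r\le2\varepsilon\). The pairing of that field with \(\nabla U\) tends to zero as \(\varepsilon\downarrow0\). Since \(\Phi\) is injective with Jacobian \(\kappa\), \eqref{eq:pair} gives
\[
 2E_0\le\int(|G|^2+U_z^2)\,d\sigma+\kappa^{-1}\mathcal E_{\kappa\beta}(v).
\]
As \(E_0=\int(|j|^2+U_z^2)\,d\sigma\), the proposition follows from \eqref{eq:major}.\qed

\section{A partition of the plane}\label{sec:5}

Inside the polygon we use the weighted cells of Bogosel, Bucur and Fragalà \cite[Theorem~2]{BBF2}. As in that theorem and in \cite[Lemma~5.1]{Li}, the weights come from a variational problem with a logarithmic cost. We extend the cells to the whole plane and then split them into half-cells.

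\begin{lemma}[Partition into half-cells]\label{th:partition}
Let \(P\) be an open convex polygon with \(k\) sides. There are \(N\le2k\) half-cells \((K_i,D_i)\) such that the sets \(K_i\) are disjoint, \(D_i=K_i\cap P\), and the angles satisfy
\[
 \alpha_i=2\pi|D_i|/|P|,\qquad \sum_i\alpha_i=2\pi .
\]
They can be chosen so that, if \(N=2k\) and every \(\alpha_i\) equals \(\pi/k\), then \(P\) is regular.
\end{lemma}

\noindent\textit{Proof.}\enspace Let \(\mathbf n_i\) be the outer unit normal of the \(i\)th side. Let \(\ell_i\) be the signed distance to its line, positive on \(P\). For \(a\in\R^k\) consider
\[
 \frac1{|P|}\int_P\min_i\bigl(a_i+\log\ell_i\bigr)\,dX
 -\frac1{2\pi}\int_{|\xi|=1}\max_i\bigl(a_i+\log(\mathbf n_i\cdot\xi)\bigr)\,d\xi,
\]
where the maximum is over the indices with \(\mathbf n_i\cdot\xi>0\). Ties occur only on null sets, so this function is continuously differentiable. It does not change when a constant is added to all the \(a_i\).

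Normalize \(\min_ia_i=0\). The first term is then bounded above. If \(a_l\) is the largest coordinate, use the index \(l\) on the half-circle \(\mathbf n_l\cdot\xi>0\). This shows that the second mean is at least \(a_l/2-O(1)\). Hence the function attains its maximum. At a maximum point put
\begin{align*}
 \Omega_i&=\{X\in\R^2:e^{a_i}\ell_i(X)<e^{a_l}\ell_l(X)\text{ for all }l\ne i\},\\
 \Sigma_i&=\{\xi\in\R^2:e^{a_i}\mathbf n_i\cdot\xi\ge e^{a_l}\mathbf n_l\cdot\xi\text{ for all }l\}.
\end{align*}
The \(\Omega_i\) are disjoint, and they cover the plane up to a null set. We have
\[
 \Omega_i+\Sigma_i\subset\Omega_i,\qquad \Omega_i\cap P=\Omega_i\cap\{\ell_i>0\}.
\]
The vanishing of the \(i\)th partial derivative says that the cone \(\Sigma_i\) has angle \(2\pi|\Omega_i\cap P|/|P|\). This is positive, since \(\Omega_i\) contains the points of \(P\) near the midpoint of the \(i\)th side. Every nonzero \(\xi\in\Sigma_i\) makes an acute angle with \(\mathbf n_i\).

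Suppose first that \(\mathbf n_i\) is not in the interior of \(\Sigma_i\). Take the positive \(x\)-axis along the edge of \(\Sigma_i\) nearer to \(\mathbf n_i\), and orient the \(y\)-axis towards the other edge. Then \((\Omega_i,\Omega_i\cap P)\) satisfies \eqref{eq:half}.

Otherwise \(\mathbf n_i\) divides \(\Sigma_i\) into two acute cones. Cut \(\Omega_i\) along the line parallel to \(\mathbf n_i\) that divides the area of \(\Omega_i\cap P\) in the ratio of their angles. Each part is a half-cell with \(c'=0\). This proves the first assertion.

Now suppose that \(N=2k\) and all the angles equal \(\pi/k\). Each \(\Sigma_i\) then has angle \(2\pi/k\) and is bisected by \(\mathbf n_i\). These cones tile the plane, so \(P\) is equiangular. Comparing adjacent cones on their common ray shows that all the \(a_i\) are equal. Thus \(\Omega_i\cap P\) consists of the points nearest to the line of the \(i\)th side, and these sets have equal areas.

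Let \(L_i\) be the side lengths, and put \(h=\frac12\cot(\pi/k)\min_iL_i\). No side of the inner parallel polygon disappears before distance \(h\). Hence the part of \(\Omega_i\cap P\) where \(\ell_i<h\) has area \(L_ih-h^2\tan(\pi/k)\). For a shortest side, the two adjacent angle bisectors meet at height \(h\), so this part is all of \(\Omega_i\cap P\). A longer side would have a larger cell. Therefore \(P\) is equilateral, and hence regular.\qed

\section{Applications}\label{sec:6}

\subsection{Right prisms}

\begin{corollary}[Capacity of a prism]
Let \(n\ge5\). Consider the right prisms of given height and volume whose base is a convex polygon with at most \(n\) sides. Up to congruence, the prism over the regular \(n\)-gon is the only one of least electrostatic capacity.
\end{corollary}

\noindent\textit{Proof.}\enspace For \(q=1\), reflection in \(z=0\) shows that \(\Capa(P)\) is \(2\pi\) times the electrostatic capacity of \(\overline P\times[-H,H]\). Inequality \eqref{eq:sum} and its equality case were proved for every \(H\ge0\).\qed

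\subsection{Dependence on the number of sides}

The first Dirichlet eigenvalue of a regular polygon of given area decreases with the number of sides, by a theorem of Dahne, Gómez-Serrano and Pech-Alberich \cite{DGP}. Capacities behave in the same way.

\begin{corollary}[Regular polygons]
For \(0<q<2\) and \(n\ge5\), we have \(c_{n-1}>c_n\) and \(c_{n-1}+c_{n+1}>2c_n\).
\end{corollary}

\noindent\textit{Proof.}\enspace Theorem~\ref{th:main}, applied to \(R_{n-1}\) and \(R_{n+1}\), gives \(c_{n-1}>c_n+d_n\) and \(c_{n+1}>c_n-d_n\).\qed

\subsection{Convex tilings}

The next statement is a capacitary counterpart of the hexagonal bound for eigenvalues in \cite[Theorem~6.3]{Li}.

\begin{corollary}[Hexagonal bound]
Let \(P_1,\ldots,P_N\) represent the orbits of a locally finite, lattice-periodic tiling of the plane by convex polygons. For \(0<q<2\),
\[
 \frac1N\sum_{i=1}^N|P_i|^{-q/2}C_q(P_i)\ge c_6 ,
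\]
with equality if and only if every tile is a regular hexagon.
\end{corollary}

\noindent\textit{Proof.}\enspace At least three edges meet at each corner of a convex tiling. Euler's formula on the torus then shows that the side counts \(k_i\) satisfy \(\sum_ik_i\le6N\). Average \eqref{eq:main} with \(n=6\), and use its equality case.\qed

\section{Concluding remarks}\label{sec:7}

Convexity of \(P\) is used only in Lemma~\ref{th:partition}, where it ensures that the plate in each cell is cut off by a single line. The cells of a nonconvex polygon can contain several pieces of the plate, separated by gaps \cite{BBF2,Li}. For the eigenvalue problem these pieces are independent, but for capacity they interact through the field above the gaps. Lemma~\ref{th:sets} and the energy inequality still apply. The conclusion of Lemma~\ref{th:plate} can fail, because closing a gap of variable width may create a convex corner. The problem of Pólya and Szegő for nonconvex plates is therefore not settled here.

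The proof of Proposition~\ref{th:support} averages a pointwise error against the angular energy of the regular polygon. For an eigenvalue problem, the corresponding average would carry a weight depending on the test function. Can the argument be adapted to show that the regular polygon minimizes the first Dirichlet eigenvalue of the fractional Laplacian?

\begin{thebibliography}{99}
\bibitem{BBBB} R. E. Barlow, D. J. Bartholomew, J. M. Bremner and H. D. Brunk, \emph{Statistical Inference under Order Restrictions}, Wiley, 1972.
\bibitem{Be} D. Betsakos, Symmetrization, symmetric stable processes, and Riesz capacities, \emph{Trans. Amer. Math. Soc.} 356 (2004), 735--755.
\bibitem{BGGK} G. Bianchi, R. J. Gardner, P. Gronchi and M. Kiderlen, The Pólya--Szegő inequality for smoothing rearrangements, \emph{J. Funct. Anal.} 287 (2024).
\bibitem{BBF1} B. Bogosel, D. Bucur and I. Fragalà, Proof of the local version of the Pólya--Szegö conjecture for the torsional rigidity of polygons, arXiv:2609.23051.
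\bibitem{BBF2} B. Bogosel, D. Bucur and I. Fragalà, Proof of the polygonal Saint-Venant inequality conjectured by Pólya--Szegö, arXiv:2611.24573.
\bibitem{BL} B. Bollobás and I. Leader, Compressions and isoperimetric inequalities, \emph{J. Combin. Theory Ser. A} 56 (1991), 47--62.
\bibitem{BS} F. Brock and A. Yu. Solynin, An approach to symmetrization via polarization, \emph{Trans. Amer. Math. Soc.} 352 (2000), 1759--1796.
\bibitem{CS} L. Caffarelli and L. Silvestre, An extension problem related to the fractional Laplacian, \emph{Comm. Partial Differential Equations} 32 (2007), 1245--1260.
\bibitem{Ca} T. Carleman, Sur une inégalité différentielle dans la théorie des fonctions analytiques, \emph{C. R. Acad. Sci. Paris} 196 (1933), 995--997.
\bibitem{DGP} J. Dahne, J. Gómez-Serrano and J. Pech-Alberich, Monotonicity of the first Dirichlet eigenvalue of regular polygons, arXiv:2601.16285.
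\bibitem{FKS} E. B. Fabes, C. E. Kenig and R. P. Serapioni, The local regularity of solutions of degenerate elliptic equations, \emph{Comm. Partial Differential Equations} 7 (1982), 77--116.
\bibitem{Ka} B. Kawohl, \emph{Rearrangements and Convexity of Level Sets in PDE}, Lecture Notes in Math. 1150, Springer, 1985.
\bibitem{Lk} N. S. Landkof, \emph{Foundations of Modern Potential Theory}, Springer, 1972.
\bibitem{La} R. S. Laugesen, Minimizing capacity among linear images of rotationally invariant conductors, arXiv:2106.10255.
\bibitem{Li} Y. Li, A proof of the polygonal Faber--Krahn inequality, arXiv:2611.27968.
\bibitem{MH} P. J. Méndez-Hernández, An isoperimetric inequality for Riesz capacities, \emph{Rocky Mountain J. Math.} 36 (2006), 675--682.
\bibitem{PSch} G. Pólya and M. Schiffer, Convexity of functionals by transplantation, \emph{J. Analyse Math.} 3 (1954), 245--345.
\bibitem{PS} G. Pólya and G. Szegő, \emph{Isoperimetric Inequalities in Mathematical Physics}, Princeton University Press, 1951.
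\bibitem{SZ} A. Yu. Solynin and V. A. Zalgaller, An isoperimetric inequality for logarithmic capacity of polygons, \emph{Ann. of Math.} 159 (2004), 277--303.
\bibitem{W} H. Wang, The Pólya--Szegő inequalities for polygons, arXiv:2611.22305.
\end{thebibliography}
\end{document}
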